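\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\wt}{\widetilde}
\newcommand{\bchi}{\boldsymbol\chi}\newcommand{\bk}{\mathbf k}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Power-law enhancement of the localisation length\\ in a two-particle Anderson chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an IID potential of small amplitude $g$ on $\Z$, one particle is localised on the scale $g^{-2}$. We prove that two interacting particles travel together, with probability bounded below, over a distance $g^{-2-c}$, $c>0$. The interaction is a Hubbard interaction of any strength, with a random spatial modulation that vanishes as a small power of $g$.
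\end{abstract}

\section{The two-particle model at weak disorder.\\ Absorbing Green's functions and spreading}

This paper is concerned with how far two interacting particles can travel in a weak random potential on $\Z$. We proceed in three steps. We reduce lower bounds on spreading to a property of Green's functions with absorption at contact (Theorem \ref{crit}). We then describe these functions for a constant Hubbard interaction, beyond the time at which one particle localises (Theorem \ref{const}). Finally, we show that with a vanishingly small modulation of the interaction the pair exceeds the one-particle localisation length by a power. This is our main result, Theorem \ref{main}.

The Hamiltonian acts in $\ell^2(\Z^2)$ and is given by
\begin{equation}\label{H}
\begin{gathered}
H=H_0+\Pi^*(U+\delta u)\Pi,\qquad H_0=h\otimes1+1\otimes h,\\
(h\psi)(x)=-\psi(x+1)-\psi(x-1)+gV_x\psi(x).
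\end{gathered}
\end{equation}
Here $(\Pi\psi)(x)=\psi(x,x)$, so the particles have interaction energy $U+\delta u_x$ when both are at $x$. The constant $U\in\R$ is arbitrary. We assume throughout:

\smallskip\noindent
(i) {\sl the $V_x$ are IID with mean $0$, variance $1$ and a bounded, compactly supported density $p_V$;}

\noindent
(ii) {\sl the $u_x$ are IID standard Gaussian variables, independent of $V$.}
\smallskip

Without interaction the relevant length is $\xi_1=g^{-2}$. The following form of the Kunz--Souillard bound \cite{KS} is checked in Section 6.

\begin{Lem}\label{KS}
For small $g>0$, $\;\E\sup_t|e^{-ith}(x,0)|\le Cg^{-1}e^{-cg^2|x|}$.
\end{Lem}

Chulaevsky and Suhov \cite{CS} proved that localisation of two particles survives a short-range interaction at large disorder. Aizenman and Warzel \cite{AW} treated any number of particles, and also sufficiently weak interactions. At small $g$, the interaction is expected to change the scale of localisation. Following work of Dorokhov \cite{Do} on bound pairs, Shepelyansky \cite{Sh} and Imry \cite{Im} predicted a pair localisation length of order $\xi_1^2$. Their argument neglects the approximate conservation of momentum, whose role was analysed in \cite{PS}. The size of the effect, and even its existence, have been disputed numerically; compare \cite{OWM,Fr} with \cite{RS,KKF,TAEF}. We know of no earlier proof of an enhancement by an unbounded factor in the weakly disordered Anderson chain.

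Write $e_x$, $e_{(x_1,x_2)}$ for the standard basis vectors. For $y>0$, an interval $I$ and $A\subset\Z^2$, set
$$
\mathsf P_{y,I}(A)=\frac y\pi\int_I\E\,\|\mathbf 1_A(H-E-iy)^{-1}e_{(0,0)}\|^2\,dE .
$$
By Plancherel's theorem, $\mathsf P_{y,\R}(A)=2y\int_0^\infty e^{-2yt}\,\E\|\mathbf 1_Ae^{-itH}e_{(0,0)}\|^2dt$. Thus $\mathsf P_{y,I}$ is the contribution of the energies in $I$ to the distribution of the pair at times of order $1/y$. From now on $I$ is a compact interval of positive length contained in
$$
\Sigma_U=\{E:\ 0<|E|<4\}\setminus\{E:\ 0<U\le E\ \text{ or }\ E\le U<0\}.
$$
The set removed consists of energies of bound pairs.

\begin{Thm}\label{main}
There is an absolute constant $a_0>0$ with the following property. Let $U\in\R$, $I\subset\Sigma_U$, $0<a\le a_0$ and $\delta=g^a$. Then there are $c,g_*>0$ such that, for $0<g\le g_*$ and all $0<y\le g^3$,
\begin{equation}\label{far}
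\mathsf P_{y,I}\big\{|x_1|\ge g^{-2-a/2000}\big\}\ge c .
\end{equation}
The particles travel together: if also $y\ge g^{100}$, then
\begin{equation}\label{near}
\mathsf P_{y,I}\big\{|x_1-x_2|>g^{-2}\log^2g\big\}\le g .
\end{equation}
\end{Thm}

In particular, if $\E\sup_t|e^{-itH}(\mathbf x,\mathbf 0)|\le g^{-C}e^{-\|\mathbf x\|/\xi_2}$ with a fixed $C$, then necessarily $\xi_2\ge\xi_1^{1+a/5000}$ for small $g$. This is the sense in which the localisation length is enhanced.

The interaction may also be taken bounded and independent of $g$, as in \cite{CS}. Use $U+(1+|x|)^{-a/20}u_x$, which tends to $U$ almost surely, and start the pair at $(x_0,x_0)$ with $x_0=\lfloor g^{-20}\rfloor$. Within distance $g^{-4}$ of $x_0$ the amplitude of the modulation is $g^a+O(g^{16})$. For $y=g^3$, the Combes--Thomas bound and the resolvent identity therefore transfer \eqref{far} to this model, with $x_1-x_0$ in place of $x_1$.

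Theorem \ref{main} falls short of the full prediction in two respects: the exponent is far from the predicted one, and the exactly translation invariant case $\delta=0$ is not covered. The role of $u$ is to let a collision change the total momentum, with probability of order $\delta^2$.

As in the numerical method of \cite{OWM}, we work with Green's functions between doubly occupied sites. We add an absorption $\kappa>0$ at contact and set
$$
T_\kappa(z)=\Pi(H-i\kappa\Pi^*\Pi-z)^{-1}\Pi^* .
$$
The first step shows that spreading with absorption implies spreading without it, at all later times.

\begin{Thm}\label{crit}
Let $I_0$ be a compact interval in the interior of $I$, and let $c'>0$. There are $\kappa_*,c>0$, depending only on $I_0,I,c'$, such that the following holds. If $\kappa\le\kappa_*$, $q\in\R$, $y_1>0$ and
\begin{equation}\label{SP}
\kappa\int_{I_0}\E\sum_x|1-e^{iqx}|^2\,|T_\kappa(E+iy_1)(x,0)|^2\,dE\ge c',
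\end{equation}
then $\mathsf P_{y,I}\{|x_1|\ge c/|q|\}\ge c$ for all $0<y<y_1$.
\end{Thm}

Theorem \ref{crit} is proved in Section 2, and \eqref{SP} is established in Sections 3--5. Section 5 follows the strategy of Black, Drogin and Hern\'andez \cite{BDH} for one particle in $d\ge2$: an $\ell^4$ bound gives concentration, and Gaussian integration by parts gives a diffusion equation of the type introduced in \cite{EKYY}. Our reference operator is itself a disordered two-particle Hamiltonian, and Sections 3--4 supply the required information about it. They use a quantitative version, at several energies, of the scaling limit of transfer matrices in \cite{KVV}.

Constants implicit in $\lesssim$ never depend on $g$, on $E\in I$ or on the parameter $w$ below. Constants $c,C$ in exponents are absolute. A quantity is \emph{negligible} if it is $O(g^m)$ for every $m$, and an event is negligible if its probability is.

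\section{Proof of Theorem \ref{crit}}

We use random operators in $\ell^2(\Z;\mathfrak h)$ which are covariant under translations by multiples of some period $\ell$. The fibre $\mathfrak h$ is $\C$, $\C^2$, $\C^4$ or $\ell^2(\Z)$. The last case is $\ell^2(\Z^2)$ in the coordinates $x_1$, $x_2-x_1$. The functional
$$
\tau(A)=\ell^{-1}\sum_{0\le x<\ell}\E\tr A(x,x)
$$
is a trace. H\"older's inequality for $\|A\|_p=(\tau|A|^p)^{1/p}$ and the usual inequalities for singular numbers hold \cite{FK}. The \emph{rank} of $A$ is the trace of its support projection. For $\mathfrak h=\C$ and $\ell=1$ we have $\|A\|_2^2=\E\|Ae_0\|^2$ and $\E|A(0,0)|\le\|A\|_1$. The identity $\E\sum_xa(x,0)=\E\sum_xa(0,x)$, valid for covariant kernels $a\ge0$, is called \emph{mass transport}. With $X$ the position operator on $\Z$, the map $A\mapsto A^{(q)}=e^{iqX}Ae^{-iqX}$ preserves $\tau$.

Call $A$ \emph{dissipative} if $\im A\ge0$. For such $A$ and $\im b<0$, put $B=(1+bA)^{-1}$ and $f_b(A)=AB$. Then $\|B\|\le|b|/|\im b|$ and
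\begin{equation}\label{f}
\begin{gathered}
\im f_b(A)=|\im b|\,f_b(A)^*f_b(A)+B^*(\im A)B,\\
f_b(A)-f_b(A')=B(A-A')B'.
\end{gathered}
\end{equation}
In particular $\|f_b(A)\|\le1/|\im b|$. Adding $b\,\Pi^*\Pi$ to a Hamiltonian replaces its projected resolvent $A$ by $f_b(A)$. The next lemma is an operator variant of the weak $L^1$ bound for the Hilbert transform.

\begin{Lem}\label{mono}
Let $A(z)=\Pi(H'-z)^{-1}\Pi^*$, where $H'=H$ or $H'=H_0+b\,\Pi^*\Pi$ with $\im b\le0$. Let $f=f_{-i\kappa}$ and $0<y<y_1$. Then
\begin{multline*}
\kappa\int_{I_0}\big\|f(A)-f(A)^{(q)}\big\|_2^2(E+iy_1)\,dE\\
\le C\int_I\big\|\im A-\im A^{(q)}\big\|_1(E+iy)\,dE+C_{I_0,I}\,\kappa .
\end{multline*}
\end{Lem}

\begin{proof}
For $\im z>y$ we have $A(z)=\pi^{-1}\int\im A(E+iy)\,(E+iy-z)^{-1}dE$, and $\pi^{-1}\int\im A(E+iy)\,dE=1$. Split $\pi^{-1}\im(A-A^{(q)})(E+iy)=\Delta_+-\Delta_-$ into positive and negative parts. Let $\Phi_\pm(z)=\int_I\Delta_\pm\,(E+iy-z)^{-1}dE$. These operators are dissipative, and
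$$
A+\Phi_-=A^{(q)}+\Phi_++\Phi_0,\qquad \|\Phi_0(z)\|\le C_{I_0,I}\quad(\re z\in I_0).
$$
By \eqref{f}, in which now $\|B\|\le1$, we get $\|f(A+\Phi_-)-f(A^{(q)}+\Phi_+)\|\le C_{I_0,I}$.

It remains to bound $D=f(A'+\Phi)-f(A')$ for $\Phi=\Phi_\pm$ and dissipative $A'$. By \eqref{f}, the singular numbers of $D$ are bounded by those of $\Phi$ and by $2/\kappa$. Also $(1-i\kappa\Phi)(1-i\kappa\Phi)^*\le2(1+\kappa^2\Phi\Phi^*)$. Hence
$$
\kappa\|D\|_2^2\le5\kappa\,\tau\frac{|\Phi|^2}{1+\kappa^2|\Phi|^2}\le10\kappa\|f(\Phi)\|_2^2\le10\im\tau f(\Phi).
$$
The function $\tau f(\Phi_\pm(z))$ is Herglotz in $\im z>y$, with modulus at most $(\im z-y)^{-1}\int_I\tau\Delta_\pm$. So the integral of its imaginary part over a horizontal line is at most $\pi\int_I\tau\Delta_\pm$.
\end{proof}

To prove Theorem \ref{crit}, take $H'=H$. The left side in Lemma \ref{mono} is then that of \eqref{SP}. With $\Psi=(H-E-iy)^{-1}\Pi^*$ we have $\im A=y\Psi^*\Psi$ and $y\int\|\Psi\|_2^2\,dE=\pi$. Moreover
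$$
\|\im A-\im A^{(q)}\|_1\le2y\|\Psi\|_2\|\Psi-\Psi^{(q)}\|_2 .
$$
For small $\kappa$, the Cauchy--Schwarz inequality thus gives a positive lower bound on
$$
\frac y\pi\int_I\|\Psi-\Psi^{(q)}\|_2^2\,dE=\int|1-e^{iqx_1}|^2\,d\mathsf P_{y,I}.
$$
Since $\mathsf P_{y,I}$ has mass at most $1$, the theorem follows. \qed

\section{The constant interaction.\\ Decomposition into energy blocks}

In this section and the next, the variables $u_x$ are absent. For $|w|\le1$, $\im w>0$, put
$$
K(z)=\Pi(H_0-z)^{-1}\Pi^*,\qquad F_w(z)=f_{U-w}(K(z)).
$$
Let $K^0$ and $F^0_w$ be the corresponding operators for $g=0$, $z=E+i0$. They are Fourier multipliers in the total momentum $p$, and
\begin{equation}\label{K0}
K^0(p)=\begin{cases}i\,(16\cos^2(p/2)-E^2)^{-1/2},&4|\cos(p/2)|>|E|,\\
-\operatorname{sgn}(E)\,(E^2-16\cos^2(p/2))^{-1/2},&4|\cos(p/2)|<|E|.\end{cases}
\end{equation}

\begin{Thm}\label{const}
There are absolute constants $c_0\in(0,1)$ and $C_0$ with the following property. Fix $0<\gamma\le1/200$ and let
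$$
N=g^{-\gamma},\qquad\mu=N^{-c_0},\qquad\eta=g^2\mu,\qquad z=E+3i\eta .
$$
Write $F_w=F_w(z)$, $\varphi=(F_w-F^0_w)e_0$ and $S_w(q)=\langle F_we_0,e^{iqX}F_we_0\rangle$. For small $g$ there is a function $\cE\ge0$, independent of $w$, with $\int_I\cE\,dE\lesssim\mu^{1/4}$, such that each of the following quantities is at most $(\im w)^{-C_0}\cE(E)$:
\begin{align*}
&\textbf{\upshape(LL)}&&\E|\varphi(0)|;\\
&\textbf{\upshape(NC)}&&\frac1{2q_*}\int_{-q_*}^{q_*}\E|\langle\varphi,e^{iqX}\varphi\rangle|\,dq,\qquad g^2N^{25}\le q_*\le\pi;\\
&\textbf{\upshape(SA)}&&\E|S_w(q)-\E S_w(q)|,\qquad|q|\le g^2;\\
&\textbf{\upshape(SL)}&&\|\im F_w-(\im w)F_w^*F_w\|_1 .
\end{align*}
\end{Thm}

The labels stand for local law, non-concentration, self-averaging and small loss. Informally, particles that have separated meet again, far from their previous meeting point, and the distribution of this step hardly depends on $V$.

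The proof uses the following further parameters.
\begin{itemize}
\item The energy scales are $\om_m=g^2N^m$. Lengths such as $1/\om_m$ are rounded to powers of $2$.
\item The threshold $\mu_1=N^{-c_1}\le\mu$ excludes exceptional energies. We call $\eps\in(-2,2)$ \emph{regular} if its distance from $\{0,\pm2\}$ is at least $\mu_1$.
\item $A\prec B$ means $A\lesssim\mu_1^{-C}B$; this absorbs logarithms and powers of $1/\mu$. We fix $c_1$ so small that each of the finitely many bounds $\prec N^{-1/2}$ below implies $\lesssim N^{-1/4}$. The constant $c_0\le c_1$ is chosen last.
\end{itemize}

We begin with one particle. Put $\rho_y(\eps)=\pi^{-1}\im(h-\eps-iy)^{-1}$, and let $\rho^0_y$ be its value at $g=0$. For regular $\eps$ write $\eps=-2\cos k$, $0<k<\pi$, and $v=2\sin k$. Let $\sigma=\operatorname{diag}(1,-1)$ and $\iota_\pm=(1,\pm1)^T$. For a bounded sequence $Q=(Q_x)$ in $SU(1,1)$ and $\alpha\in\R$, define operators in $\ell^2(\Z;\C^2)$ by
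\begin{equation}\label{D}
\begin{gathered}
(DA)(x)=e^{-ik'\sigma}A(x+1)-Q_xA(x),\qquad k'=k+\frac{\alpha+i\eta}v,\\
\varrho_Q(\alpha)=\frac\eta{\pi v^2}(D^{-1})^*D^{-1}.
\end{gathered}
\end{equation}
The operator $h$ corresponds to $Q^V_x=1-igv^{-1}V_x\,\iota_-\iota_+^T$.

\begin{Def}
Let $\ell_0=1/\om_{16}$. An \emph{ideal sequence} at $\eps$ has $Q_x=1$ for $x\notin\ell_0\Z$ and
$$
Q_x=Q(r_x):=(1-|r_x|^2)^{-1/2}\begin{pmatrix}1&r_x\\\bar r_x&1\end{pmatrix},\qquad r_x=\frac{g\sqrt{\ell_0}}v\,\zeta_x,\qquad x\in\ell_0\Z .
$$
The $\zeta_x$ are IID standard complex Gaussian variables, replaced by $0$ if their modulus exceeds $|\log g|$.
\end{Def}

The next lemma is proved in Section 6.

\begin{Lem}\label{one}
Let $\eps$ be regular and $|\alpha|\le2\om_3$.

{\rm(i)} $\|\rho_\eta(\eps+\alpha)-\iota_-^T\varrho_{Q^V}(\alpha)\iota_-\|_1\prec N^{-1/2}$. For $y=\eta+\om_1/3$, also $\|\rho_y(\eps)-\rho_y^0(\eps)\|_1\prec N^{-1/2}$.

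{\rm(ii)} Let $\chi=\operatorname{diag}(\chi_+,\chi_-)$, where $\chi_\pm$ is a smooth Fourier cutoff, equal to $1$ within $\om_1$ of $\pm(k+\alpha/v)$ and supported within $2\om_1$ of it. Let $\varrho=\varrho_Q(\alpha)$, with $Q=Q^V$ or $Q$ ideal. Then $\|\varrho-\chi\varrho\chi\|_1\prec N^{-1/2}$. The diagonal entries of $\rho_\eta(\eps+\alpha)$, $\varrho$ and $\chi\varrho\chi$ at a given site are $\prec1$ outside a negligible event.

{\rm(iii)} Take at most eight regular energies with $\big||\eps_i|-|\eps_j|\big|\ge\om_{24}$ for $i\ne j$. One can couple $V$ covariantly with ideal sequences $Q^i$ at $\eps_i$ and phases $\theta_i:\Z\to\R/2\pi\Z$ so that, at each $\eps_i$ and for all $|\alpha|\le2\om_3$,
$$
\|\varrho_{Q^V}(\alpha)-e^{i\theta_i\sigma}\varrho_{Q^i}(\alpha)e^{-i\theta_i\sigma}\|_1\prec N^{-1/2}.
$$
The $Q^i$ are independent of each other and of the family $\theta=(\theta_i)$. For each $x$, the $\theta_i(x)$ are independent. Finally, $\|[e^{i\theta_i},\chi]\|_2^2\prec g^2$ for the Fourier projection $\chi$ onto any arc.
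\end{Lem}

To pass to two particles, put $(A\circ B)(x,y)=A(x,y)\otimes B(x,y)$. This product preserves positivity. So, for $A=A^*$ and $B\ge0$,
\begin{equation}\label{had}
\|A\circ B\|_1\le\tau(|A|\circ B),
\end{equation}
and the right side involves only diagonal entries of $|A|$ and $B$. The spectral theorem and the Poisson formula give
\begin{equation}\label{Krep}
K(\zeta+2iy)=\iint\frac{\rho_y(\eps_1)\circ\rho_y(\eps_2)}{\eps_1+\eps_2-\zeta}\,d\eps_1d\eps_2,\qquad\im\zeta>0 .
\end{equation}

\begin{Def}
Given $E$, \emph{block} $j\in\Z$ is the pair of energies $\eps^j_1=j\om_3$, $\eps^j_2=E-j\om_3$. It is \emph{admissible} if both are regular and $\eps_2^j-\eps_1^j\ge\mu_1$. Two admissible blocks are \emph{distant} if their four energies satisfy the condition of Lemma \ref{one}{\rm(iii)}.
\end{Def}

For $\nu=(\nu_1,\nu_2)\in\{\pm1\}^2$, let $p_\nu(\eps)=\nu_1k(\eps)+\nu_2k(E-\eps)$ modulo $2\pi$. An admissible block defines four arcs $p_\nu([\eps^j_1,\eps^j_1+\om_3))$. Since $E\ne0$, the equation $-2\cos k-2\cos(p-k)=E$ determines the unordered pair $\{k,p-k\}$. Hence all these arcs, for all $j$ and $\nu$, are disjoint. From $p_\nu'=\nu_1/v_1-\nu_2/v_2$ and $v_1^2-v_2^2=E(\eps_2-\eps_1)$ we get
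\begin{equation}\label{slope}
\mu_1\lesssim|p_\nu'|\lesssim\mu_1^{-1/2}.
\end{equation}

Let $\bchi_j$ be the diagonal matrix of the four Fourier projections onto the arcs, acting in $\ell^2(\Z;\C^4)$. Let $\chi_j$ be their sum, acting in $\ell^2(\Z)$, and put $\chi_*=1-\sum_j\chi_j$. With $J=(\iota_-\otimes\iota_-)^T$, the operator $J\bchi_j$ is a partial isometry from the range of $\bchi_j$ onto that of $\chi_j$. Set $\bk_j=\operatorname{diag}\big(K^0(p_\nu(\eps_1^j))\big)$ and, for $|s|\le\om_2$,
\begin{equation}\label{R}
R_j(s)=2\int_0^{\om_3}d\alpha_1\int_{|\alpha_1+\alpha_2-s|\le\om_2}\Gamma(\alpha_1+\alpha_2-s)\,\varrho_1(\alpha_1)\circ\varrho_2(\alpha_2)\,d\alpha_2 .
\end{equation}
Here $\varrho_i$ is $\varrho_{Q^V}$ at the energy $\eps^j_i$, and $\Gamma(x)=(x-i\eta)^{-1}-(x-i\eta-i\om_1)^{-1}$.

\begin{Lem}\label{dec}
Uniformly in $|s|\le\om_2$, we have $\|R_j(s)-\bchi_jR_j(s)\bchi_j\|_1\lesssim\om_3N^{-1/4}$ and
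\begin{gather}
\int_I\|K(z+s+i\om_1)-K^0\|_1\,dE\lesssim N^{-c},\label{short}\\
\int_I\Big\|K(z+s)-\chi_*K^0-\sum_jJ\bchi_j\big(\bk_j+R_j(s)\big)\bchi_jJ^*\Big\|_1dE\lesssim N^{-c}.\label{long}
\end{gather}
The sum is over admissible blocks, and $c\in(0,1)$ does not depend on $c_0$.
\end{Lem}

\begin{proof}
For $y\le\om_1$, the probability measure $\rho_y(\eps)(0,0)\,d\eps$ gives mass $\lesssim\mu_1^{1/2}$ to every interval of length $\mu_1$, and also to $\{|\eps|>2\}$. Indeed, $\|gV\|\ll\mu_1$, so $\|(h-\eps-i\mu_1)^{-1}e_0\|$ is at most twice its value at $g=0$.

Apply \eqref{Krep} with $y=\im\zeta=\eta+\om_1/3$. The integral over $I$ of the modulus of the kernel is $\lesssim|\log g|$. By \eqref{had} and Lemma \ref{one}(i), replacing $h$ by its value at $g=0$ costs
$$
\lesssim|\log g|\int\|\rho_y(\eps)-\rho_y^0(\eps)\|_1\,d\eps\lesssim|\log g|\,(\mu_1^{1/2}+N^{-1/4}).
$$
The symbol \eqref{K0} has only inverse square root singularities, so moving the spectral parameter to $E+i0$ costs $\lesssim\om_2^{1/2}$. This proves \eqref{short}.

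Next, $K(z+s)-K(z+s+i\om_1)$ is the integral of $\rho_\eta(\eps_1)\circ\rho_\eta(\eps_2)$ against $\Gamma(\eps_1+\eps_2-E-s)$. We have $\int|\Gamma|\lesssim|\log g|$ and $\int_{|x|>\om_2}|\Gamma|\lesssim1/N$. Cut off $\Gamma$ at $\om_2$, restrict to $\eps_1<\eps_2$ by symmetry, and discard the non-admissible blocks. The discarded pairs $(\eps_1,\eps_2)$ lie in an $E$-independent set of mass $\lesssim\mu_1^{1/2}$. So, after integration over $E$, these steps cost $\lesssim N^{-1}+\mu_1^{1/2}|\log g|$.

By \eqref{had} and Lemma \ref{one}(i),(ii), block $j$ now contributes $JR_j(s)J^*$, with error $\prec\om_3N^{-1/2}$. With the same error we may insert the cutoffs of Lemma \ref{one}(ii) in \eqref{R}. The $\nu$-component of the integrand then has momenta at distance $\prec\om_2$ from $p_\nu(\eps^j_1+\alpha_1)$. By \eqref{slope}, they lie in the corresponding arc except for a set of $\alpha_1$ of measure $\prec\om_2$. This proves the first assertion. Finally, $K^0$ varies by $\prec\om_3$ on each arc, and there are $O(1/\om_3)$ blocks. This gives \eqref{long}.
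\end{proof}

\section{Distant blocks. Proof of Theorem \ref{const}}

Fix $w$ and write $f=f_{U-w}$, $F=F_w$, $F^0=F_w^0$. In this section $\lesssim$ and $O(\cdot)$ also absorb factors $(\im w)^{-C}$. By \eqref{f}, $\|f(A)-f(A')\|_1\lesssim\|A-A'\|_1$ for dissipative $A,A'$. Extend $f$ to arbitrary $A'$ by $f(A')=f(\re A'+i(\im A')_+)$. The same bound then holds whenever $A$ is dissipative, because $\|(\im A')_-\|_1\le\|A-A'\|_1$.

Let $\cE_0(E)$ be the sum of $N^{-c}$, the integrands of \eqref{short} and \eqref{long} at $s=0$, and the integral of the latter integrand over $|s|\le\om_2$ against the Poisson kernel of width $\om_1$. Then $\int_I\cE_0\lesssim N^{-c}$. We write $A_j\approx B_j$ if $\|A_j-B_j\|_1\le\epsilon_j$, where $\epsilon_j$ does not depend on the coupling chosen in Lemma \ref{one}(iii), and $\sum_j\epsilon_j\lesssim\cE_0$ both at $s=0$ and after this Poisson integration.

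Take any coupling that includes the two energies of block $j$, labelled $1$ and $2$. Let $\wt R_j(s)$ be \eqref{R} computed with the ideal sequences $Q^1,Q^2$. Put
\begin{gather*}
\wt K_j(s)=\bk_j\bchi_j+\wt R_j(s),\qquad\wt F_j(s)=f(\wt K_j(s)),\\
\Theta=e^{i\theta_1\sigma}\otimes e^{i\theta_2\sigma},\qquad\cJ_j=J\bchi_j\Theta .
\end{gather*}
Note that $\cJ_j\cJ_j^*=\chi_j$, and that $\wt F_j(s)$ depends only on $Q^1,Q^2$.

\begin{Lem}\label{blocks}
We have $\|F-\chi_*F^0-\sum_j\chi_jF\chi_j\|_1\lesssim\cE_0$, and
\begin{align}
\wt F_j(s)&\approx\cJ_j^*F(z+s)\cJ_j,\label{sur}\\
\chi_j(F-F^0)\chi_j&\approx\cJ_j\big(\wt F_j(0)-\E\wt F_j(0)\big)\cJ_j^*.\label{cent}
\end{align}
\end{Lem}

\begin{proof}
Recall that $\sum_j\|\chi_jA\chi_j\|_1\le\|A\|_1$. So the dissipative operators $K_j=\chi_jK(z+s)\chi_j$ are $\approx$ the summands in \eqref{long}, and $K(z+s)$ differs from $\chi_*K^0+\sum K_j$ by at most twice the error there. Applying $f$ gives the first assertion, and $f(K_j)\approx\chi_jF(z+s)\chi_j$.

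The operator $\Theta\bchi_j\Theta^*-\bchi_j$ has rank $\prec\om_3$. By Lemma \ref{one}(iii), its $\|\cdot\|_1$-norm is $\prec(g^2\om_3)^{1/2}$, so $\Theta\bchi_j\Theta^*\approx\bchi_j$. By the same lemma and \eqref{had}, $\Theta\wt R_j\Theta^*\approx R_j$. With Lemma \ref{dec} we obtain $\wt K_j(s)\approx\cJ_j^*K_j\cJ_j$, and \eqref{sur} follows.

The main point is that
\begin{equation}\label{flat}
\E\wt F_j(s)\approx\E\wt F_j(0).
\end{equation}
Let $s=s_1+s_2$ with $|s_i|\prec\om_2$. Put $\lambda_i(x)=\lambda_i(0)+s_ix/v_i$, with new independent uniform phases $\lambda_i(0)$. The sequences $Q'^i=e^{-i\lambda_i\sigma}Q^ie^{i\lambda_i\sigma}$ are ideal, and independent of each other and of the $\lambda_i$. Directly from \eqref{D},
$$
\varrho_{Q^i}(\alpha+s_i)=e^{i\lambda_i\sigma}\varrho_{Q'^i}(\alpha)e^{-i\lambda_i\sigma}.
$$
Let $\Lambda=e^{i\lambda_1\sigma}\otimes e^{i\lambda_2\sigma}$. Conjugation by $\Lambda$ moves the arcs by $\prec\om_2$, and the substitution $\alpha_i\to\alpha_i+s_i$ moves the range of $\alpha_1$ in \eqref{R} by $\prec\om_2$. Thus $\wt K_j(s)\approx\Lambda\wt K_j'(0)\Lambda^*$, where the prime refers to $Q'$. The left side is close to a dissipative operator, so $\wt F_j(s)\approx\Lambda\wt F'_j(0)\Lambda^*$.

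The $(\nu,\nu')$ components of the right side with $\nu\ne\nu'$ have mean zero, because of the uniform phases. For the $(\nu,\nu)$ component, choose $s_1,s_2$ with $\nu_1s_1/v_1+\nu_2s_2/v_2=0$; by \eqref{slope} this is compatible with $|s_i|\prec\om_2$. Then $\Lambda$ acts on this component as a constant phase, and the mean is that of the same component of $\wt F_j(0)$. This proves \eqref{flat}.

Now integrate \eqref{sur} against the Poisson kernel of width $\om_1$. Its mass outside $|s|\le\om_2$ is $O(1/N)$, and the Poisson integral of $F(z+s)$ is $F(z+i\om_1)$. By \eqref{flat} and \eqref{short},
$$
\E\wt F_j(0)\approx\E\,\cJ_j^*F^0\cJ_j\approx f(\bk_j)\bchi_j .
$$
Since $\cJ_jf(\bk_j)\bchi_j\cJ_j^*\approx\chi_jF^0$, we obtain \eqref{cent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{const}]
For the first three properties we may assume $\cE_0(E)\le1$. Retain only the blocks which are admissible with $\mu$ in place of $\mu_1$. The arcs of the other blocks have total length $O(\mu^{1/2})$. Hence
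\begin{equation}\label{keep}
\Big\|F-F^0-\sum_jY_j\Big\|_1\lesssim\mu^{1/2}+\cE_0,\qquad Y_j=\chi_j(F-F^0)\chi_j ,
\end{equation}
with the sum over retained blocks, and the same bound holds for $\|\cdot\|_2^2$. The retained arcs have lengths between $c\mu\om_3$ and $C\om_3/\mu$. Each block is distant from all but $O(\om_{24}/\om_3)$ others.

Let $\wt Y_j$ be the right side of \eqref{cent}. The original operators are covariant under all translations. We may therefore replace the origin by a site $x$ and average over a period of the coupling; this average is understood below.

\smallskip
\textbf{(LL).} Both $Y_j(x,x)$ and $\wt Y_j(x,x)$ are $O(\om_3/\mu)$. Expand $\E|\sum_jY_j(x,x)|^2$. Non-distant pairs contribute $\lesssim\mu^{-C}\om_{24}$. For each distant pair, choose a coupling for its four energies and replace $Y$ by $\wt Y$. The total error is $\lesssim\mu^{-C}\cE_0$. The new terms vanish, since the two factors are independent and centred conditionally on $\theta$.

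\smallskip
\textbf{(NC).} Let $a_{ij}(q)=\langle Y_ie_x,e^{iqX}Y_je_x\rangle$. Both $\|Y_je_x\|^2$ and $\|\wt Y_je_x\|^2$ are $O(\om_3/\mu)$. Also, $a_{ij}(q)=0$ unless an arc of $i$ meets the translate by $q$ of an arc of $j$. Thus, for fixed $q$, each index has $O(\mu^{-2})$ partners. For fixed $i,j$, the function $a_{ij}$ is supported on a set of measure $O(\om_3/\mu)$.

Expand $\E|\sum a_{ij}|^2=\sum\E\,a_{ij}\overline{a_{i'j'}}$ and average over $|q|\le q_*$. The terms in which $i,j$ or $i',j'$ are not distant contribute $\lesssim\mu^{-C}\om_{24}/q_*\le\mu^{-C}/N$. The other terms containing a non-distant pair contribute $\lesssim\mu^{-C}\om_{24}$. In each remaining term, couple the eight energies and replace $Y$ by $\wt Y$. The expectation becomes zero, and the total error is
$$
\lesssim\mu^{-C}\sum_j(\om_3\epsilon_j)^{1/2}\lesssim\mu^{-C}\cE_0^{1/2}.
$$

\smallskip
\textbf{(SA).} We have $S_w(q)=(F^*F^{(q)})(0,0)$. By \eqref{keep}, we may replace $F$ by the sum of the retained $F_j=\chi_jF\chi_j$ and a deterministic multiplier supported off their arcs. The products of different summands have total $\|\cdot\|_1$-norm $\lesssim|q|/\om_3\le N^{-3}$, since there are $O(1/\om_3)$ endpoints of arcs. By \eqref{sur} and $\bchi_j^{(q)}\approx\bchi_j\approx\Theta\bchi_j\Theta^*$,
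$$
F_j^*F_j^{(q)}\approx J\Theta\,\big(\bchi_j\wt F_j(0)^*\bchi_j\wt F_j(0)^{(q)}\bchi_j\big)\,\Theta^*J^* .
$$
The $(x,x)$ entries of both sides are $O(\om_3/\mu)$. That of the right side depends only on $Q^1,Q^2,\theta_1(x),\theta_2(x)$, so these entries are independent for distant blocks. As for (LL), the variance of $\sum_j(F_j^*F_j^{(q)})(x,x)$ is $\lesssim\mu^{-C}\cE_0$.

\smallskip
The first three quantities in the theorem are therefore $\lesssim\mu^{1/4}+\mu^{-C}\cE_0^{1/4}$. The integral of this function over $I$ is $O(\mu^{1/4})$ if $c_0$ is small enough.

\smallskip
\textbf{(SL).} Let $\Psi=(H_0-z)^{-1}\Pi^*$ and $B=(1+(U-w)K)^{-1}$. By \eqref{f}, the quantity to be bounded is $3\eta\|\Psi B\|_2^2$, and $\|\sqrt\eta\,\Psi B\|\lesssim1$. Let $P$ be the projection onto $|x_1-x_2|\le g^{-2}\log^2g$. By Plancherel's theorem and Lemma \ref{KS}, $\eta\int\|(1-P)\Psi\|_2^2\,dE$ is negligible. For the other part,
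$$
\eta\|P\Psi B\|_2^2\lesssim\sqrt\eta\,\|P\Psi\|_1\le\sqrt\eta\,\big\|P|H_0-z|^{-1/2}\big\|_2\,\big\||H_0-z|^{-1/2}\Pi^*\big\|_2 .
$$
We have $\int_I|H_0-z|^{-1}dE\le C|\log g|$. So the integral of the right side is at most $C(\eta\,\tau(P))^{1/2}|\log g|\le C\mu^{1/4}$.
\end{proof}

\section{The modulated interaction.\\ Proof of Theorem \ref{main}}

Put $[A]=(\E\sum_x|A(x,0)|^4)^{1/4}$. Then $[A]\le\|A\|_4$, and $[A]^2=\|\Pi(A\otimes A)\Pi^*\|_2$. Since $\|(A\otimes A)\Pi^*\|_4=[A^*A]$, H\"older's inequality gives
\begin{equation}\label{four}
[A_1^*BA_2]^2\le\|B\|_\infty^2\,[A_1^*A_1]\,[A_2^*A_2].
\end{equation}
In particular, $[\,\cdot\,]$ is monotone on positive operators.

Let $m=m(E)=\int(1/K^0(p)+U)^{-1}dp/2\pi$. If $U\ne0$, the assumption $I\subset\Sigma_U$ keeps $1/K^0+U$ away from zero. For every $U$, \eqref{K0} gives $|m|\lesssim1$ and $\im m\gtrsim1$. For small $w$ in a fixed cone $|\re w|\le C\im w$, it also gives $|F_w^0(p)|\lesssim(|K^0(p)|^{-1}+|w|)^{-1}$ and
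\begin{equation}\label{clean}
[F^0_w]\lesssim1,\qquad\|F^0_w\|_2^2\lesssim\log(1/|w|),\qquad|F^0_w(0,0)-m|\lesssim|w|^{1/2}.
\end{equation}
The first of these bounds is the Hausdorff--Young inequality, as $K^0\in L^{4/3}$.

Use Theorem \ref{const} with $\gamma=1/200$, and keep its $z=E+3i\eta$. Call $E$ \emph{good} if $\cE(E)\le\mu^{1/8}$. The other energies in $I$ have measure $\lesssim\mu^{1/8}$. We call a quantity \emph{tiny} if it is $\lesssim\delta^{-C}\mu^{1/8}$. By taking $a_0$ small, we make the finitely many tiny quantities below $O(\delta^{100})$. For good $E$ and $\im w\gtrsim\delta^2$, all four errors in Theorem \ref{const} are tiny. Set
\begin{gather*}
n=\delta^{-1/400},\qquad\kappa=\delta^2/n,\qquad w=\delta^2m+i\kappa,\qquad M=K(z)^{-1}+U,\\
T=T_\kappa(z)=(M+\delta u-i\kappa)^{-1},\qquad F=F_w=(M-w)^{-1}.
\end{gather*}
One may think of $n$ as the number of momentum-changing collisions before absorption. We have $\im M\le0$, and $T,F$ are symmetric matrices. Writing $\partial_y=\partial/\partial u_y$,
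\begin{equation}\label{ward}
\kappa\|Te_0\|^2\le\im T(0,0),\qquad\partial_yT(x,x')=-\delta\,T(x,y)T(y,x').
\end{equation}
The Combes--Thomas bound justifies Gaussian integration by parts in the infinite sums below. In Lemmas \ref{apriori}--\ref{diff}, $E$ is good.

\begin{Lem}\label{apriori}
$[T]\lesssim n^3$.
\end{Lem}

\begin{proof}
Let $\kappa_1=n\delta^2$, and let $G=F_{i\kappa_1}=W|G|$ be the polar decomposition. For $\kappa'\ge\kappa_1$ we have $(M-i\kappa')(M-i\kappa')^*\le2(|G|^{-2}+\kappa'^2)$. Hence $\im F_{i\kappa'}\ge\frac12\kappa'(|G|^{-2}+\kappa'^2)^{-1}$. Integrating up to a small constant $c$ gives
$$
|G|\le C+C\int_{\kappa_1}^{c}\im F_{i\kappa'}\,\frac{d\kappa'}{\kappa'} .
$$
Now $\sum_x|\varphi(x)|^4=\int|\langle\varphi,e^{iqX}\varphi\rangle|^2dq/2\pi$. So (NC) and \eqref{clean} give $[F_{i\kappa'}]\lesssim1$. By (LL) and $\|F_{i\kappa'}\|\le\delta^{-2}$, the moment of $F_{i\kappa'}(0,0)$ of order $p=48000$ is bounded. Thus, with $d_x=|G|(x,x)$,
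$$
[\,|G|\,]+\|d\|_p\lesssim|\log\delta| .
$$
By symmetry, $W|G|W^*=|G^*|$ is the complex conjugate of $|G|$.

We have $T_1:=T_{\kappa_1}=W|G|^{1/2}(1+Z)^{-1}|G|^{1/2}$, where
$$
Z=\delta\sum_xu_x\,\big(|G|^{1/2}e_x\big)\big(|G|^{1/2}W^*e_x\big)^* .
$$
Both vectors in the $x$th term have squared norm $d_x$. The noncommutative Khintchine inequality \cite{LP} bounds the $L^p$ Schatten norm of a Gaussian sum $\sum u_xA_x$ by $C_p$ times those of $(\sum A_xA_x^*)^{1/2}$ and $(\sum A_x^*A_x)^{1/2}$. Apply it, conditionally on $V$, to compressions of $Z$ to long intervals, and pass to the trace per unit length. This gives
$$
\|Z\|_p\lesssim\delta\kappa_1^{-1/2}\|d\|_p^{1/2}\lesssim n^{-1/3}.
$$
Define $T_1'$ like $T_1$, with $Z\mathbf 1_{|Z|\le1/2}$ in place of $Z$. Then $T_1-T_1'$ has rank $\lesssim n^{-p/3}=\delta^{40}$.

Finally, $T=T_1-i(\kappa_1-\kappa)T_1^2-(\kappa_1-\kappa)^2T_1TT_1$. Replacing $T_1$ by $T_1'$ here makes an error of norm $O(1/\kappa)$ and rank $O(\delta^{40})$, which is $O(1)$ in $\|\cdot\|_4$. The result has the form $W|G|^{1/2}B|G|^{1/2}$ with $\|B\|\lesssim\kappa_1/\kappa=n^2$. Now use \eqref{four}.
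\end{proof}

\begin{Lem}\label{law}
Let $\Delta_x=T(x,x)-m$. Then $\E|\Delta_0|\lesssim\delta^{1/8}n^8$ and $\E\,|\Delta_0|^2|T(0,0)|\lesssim n^{-4}$.
\end{Lem}

\begin{proof}
Let $\E_u$ be the expectation over $u$. Put $t_x=\E_uT(x,x)$ and $\Delta^\circ_x=T(x,x)-t_x$. The Gaussian Poincar\'e inequality and \eqref{ward} give $\E|\Delta_0^\circ|^2\le\delta^2[T]^4$. By mass transport, \eqref{ward} and H\"older's inequality,
$$
\E\|\Delta^\circ Te_0\|^2\le\kappa^{-1}\E\,|\Delta_0^\circ|^2|T(0,0)|\lesssim\kappa^{-1}\delta n^{12}.
$$
Let $\hat T=(M-\delta^2t-i\kappa)^{-1}$ and $\hat t=\hat T(0,0)$. Integration by parts gives $\E_uT=\hat T+\delta^2\hat T\,\E_u(\Delta^\circ T)$. Put $r=t_0-\hat t$. As $\kappa\|\hat T^*e_0\|^2\le|\hat t|\le|t_0|+|r|$, we get $(\E|r|)^2\lesssim\delta n^{14}(n^3+\E|r|)$. With (LL) and \eqref{clean}, it follows that
$$
r_*:=|r|+|F(0,0)-m|\quad\text{satisfies}\quad\E r_*\lesssim\delta^{1/2}n^9 .
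$$

We compare $t$ with $m$ using a hyperbolic distance, as is done on trees in \cite{FHS}. Let $b_x=\im t_x+1/n$ and $\psi_x=|t_x-m|^2/b_x$. We have $\hat T-F=\delta^2F(t-m)\hat T$ and $\delta^2\sum_xb_x|\hat T(x,0)|^2\le\im\hat t$. By the Cauchy--Schwarz inequality,
$$
\hat\psi:=\frac{|\hat t-F(0,0)|^2}{\im\hat t}\le\delta^2\sum_x|F(0,x)|^2\psi_x .
$$
Also $\delta^2\|Fe_0\|^2\le\im F(0,0)/(\im m+1/n)$, and $\psi_0\le\delta^{-7}$. Mass transport, (LL) and \eqref{clean} therefore give
$$
\E\hat\psi\le(1-c/n)\,\E\psi_0+\text{tiny}.
$$
If $r_*\le1/2n$, the inequality $|x+y|^2/(b+b')\le|x|^2/b+|y|^2/b'$ gives $\psi_0\le\hat\psi+r_*$. The complementary event has probability $\lesssim\delta^{1/2}n^{10}$. On it we use $\psi_0\le n|t_0-m|^2$ and Lemma \ref{apriori}, which bound its contribution by $O(\delta^{1/4}n^{12})$. Hence $\E\psi_0\lesssim\delta^{1/4}n^{13}$, and
$$
\E|t_0-m|\le(\E\psi_0\,\E b_0)^{1/2}\lesssim\delta^{1/8}n^8 .
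$$
This proves the first bound. By H\"older's inequality and Lemma \ref{apriori}, the second expectation is $\lesssim(\E|\Delta_0|)^{1/3}n^8\lesssim\delta^{1/24}n^{11}\le n^{-4}$.
\end{proof}

\begin{Lem}\label{diff}
Let $\Xi(q)=\E\sum_xe^{iqx}|T(x,0)|^2$ and $\bar S(q)=\delta^2\E S_w(q)$. For $|q|\le g^2$,
$$
\big(1-\bar S(q)\big)\,\delta^2\,\Xi(q)=\bar S(q)+O(1/n),\qquad 1-\bar S(0)\asymp1/n .
$$
\end{Lem}

\begin{proof}
By (SL), (LL) and \eqref{clean}, $\bar S(0)=(\im m+O(\delta))/(\im m+1/n)$. This is the second assertion.

Put $\phi=Te_0$ and $\zeta(x)=\delta(u_x-\partial_x)\phi(x)$. The resolvent identity and \eqref{ward} give
$$
\phi=F(e_0-\zeta)+\delta^2F\Delta\phi .
$$
We have $\|\delta^2F\|\lesssim1$. By Lemma \ref{law} and mass transport, $\E\|\phi\|^2\lesssim1/\kappa$ and $\E\|\Delta\phi\|^2\lesssim n^{-4}/\kappa$. Let $B=F^*e^{iqX}F$. Since $\E_u\zeta=0$,
$$
\Xi(q)=\E S_w(q)+\E\langle\zeta,B\zeta\rangle+O(\delta^{-2}/n).
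$$
Two integrations by parts give
$$
\E_u\,\overline{\zeta(x)}\zeta(y)=\delta^2\mathbf 1_{x=y}\E_u|\phi(x)|^2+\delta^4\,\E_u\,|T(x,y)|^2\phi(x)\overline{\phi(y)} .
$$
The variable $e^{-iqx}B(x,x)$ is the translate of $S_w(q)$. By (SA) and mass transport, the first term thus contributes $\bar S(q)\Xi(q)$, with a tiny error.

For the second term use $2|\phi(x)\phi(y)|\le|\phi(x)|^2+|\phi(y)|^2$, mass transport and \eqref{ward}. Its contribution is at most
$$
\frac{\delta^4}\kappa\,\E\Big(|T(0,0)|\,\big(\|Be_0\|+\|B^*e_0\|\big)\,\|Te_0\|_{\ell^4}^2\Big).
$$
Here $\|Be_0\|+\|B^*e_0\|\lesssim\delta^{-3}|F(0,0)|^{1/2}$. By Lemma \ref{apriori} the contribution is $\lesssim\delta n^9/\kappa\le\delta^{-2}/n$.
\end{proof}

Lemma \ref{diff} is the equation of a random walk making about $n$ steps. It remains to show that a step has length close to $g^{-2}$. Fix compact intervals $I_1\subset I_0\subset I$ of positive length, each in the interior of the next.

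\begin{Lem}\label{step}
There are $q_0$ with $|q_0|\le g^2n^{1/12}$ and a set of good energies in $I_0$, of measure $\gtrsim1$, on which $\delta^2\|F-F^{(q_0)}\|_2^2\gtrsim1$.
\end{Lem}

\begin{proof}
Apply Theorem \ref{const} a second time, with $\gamma'=a/120000$. Its parameters satisfy $N'^{25}=n^{1/12}$ and $\eta'>\eta$. Take $w'=i(\kappa_0+\delta^2)$, with a small constant $\kappa_0$, and let $F'=F_{w'}(E+3i\eta')$. The errors then tend to zero in $L^1(I)$ as $g\to0$. By (NC), there is $q_0$ with $|q_0|\le g^2n^{1/12}$ for which $\int_I\E|\langle\varphi,e^{iq_0X}\varphi\rangle|\,dE=o(1)$. Outside a set of energies of measure $o(1)$, we therefore have
$$
\|F'-F'^{(q_0)}\|_2\ge\sqrt2\,\|F'\|_2-4\|F^0_{w'}\|_2-o(1)\gtrsim\kappa_0^{-1/2}.
$$
The last step uses (SL), (LL) and \eqref{clean}, and its constant does not depend on the small number $\kappa_0$.

Apply Lemma \ref{mono} to $A=F_{i\delta^2}$, with absorption $\kappa_0$, heights $3\eta<3\eta'$ and intervals $I_1\subset I_0$. For $\kappa_0$ small enough it gives $\int_{I_0}\|\im A-\im A^{(q_0)}\|_1\,dE\gtrsim1$ at $z=E+3i\eta$. By (SL), we may replace $\im A$ by $\delta^2A^*A$ with a tiny error. Since $\delta^2\int\|A\|_2^2\,dE\le\pi$, the Cauchy--Schwarz inequality yields
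$$
\int_{I_0}\delta^2\|A-A^{(q_0)}\|_2^2\,dE\gtrsim1 .
$$
The energies which are not good make a tiny contribution. At good energies the integrand is bounded, by (LL). So it is $\gtrsim1$ on a set of good energies of measure $\gtrsim1$. Finally, $A-A^{(q_0)}=B(F-F^{(q_0)})B^{(q_0)}$, where $B=1+(i\delta^2-w)A$ has norm $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $l=\lceil n^{1/3}\rceil$ and $q=q_0/l$, so that $|q|\le g^2n^{-1/4}$. By the triangle inequality, $\|F-F^{(q_0)}\|_2\le l\,\|F-F^{(q)}\|_2$. On the set of Lemma \ref{step},
$$
\re\big(1-\bar S(q)\big)\ge\bar S(0)-\re\bar S(q)=\tfrac12\delta^2\|F-F^{(q)}\|_2^2\gtrsim n^{-2/3}.
$$
Lemma \ref{diff} now gives $\kappa|\Xi(q)|\lesssim n^{-1/3}$ and $\kappa\,\Xi(0)\gtrsim1$. The left side of \eqref{SP}, with $y_1=3\eta$, equals $2\kappa\int_{I_0}(\Xi(0)-\re\Xi(q))\,dE$, so it is $\gtrsim1$. Since $1/|q|\ge g^{-2-a/1600}$ and $3\eta>g^3$, Theorem \ref{crit} gives \eqref{far}.

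For \eqref{near}, let $\Psi_0=(H_0-E-iy)^{-1}\Pi^*$ and $\Psi=(H-E-iy)^{-1}\Pi^*$. Then $\Psi=\Psi_0(1-(U+\delta u)\Pi\Psi)$. With $P$ as in the proof of (SL),
$$
\|(1-P)\Psi\|_2^2\lesssim y^{-2}\|(1-P)\Psi_0\|_4^2\le y^{-3}\|(1-P)\Psi_0\|_2 .
$$
For $y\ge g^{100}$, the integral over $I$ is negligible by Lemma \ref{KS}.
\end{proof}

\section{Proofs of Lemmas \ref{one} and \ref{KS}}

\begin{proof}[Proof of Lemma \ref{one}]
\emph{Bounds on $D^{-1}$.} Let $A\in\ell^2$ and $A'(x)=e^{-ik'\sigma}A(x+1)$. Then $\langle A',\sigma A'\rangle\ge\langle A,\sigma A\rangle+c\im k'\,\|A\|^2$, whereas $\langle QA,\sigma QA\rangle=\langle A,\sigma A\rangle$. Hence $\|DA\|\gtrsim\im k'\,\|A\|$. Since $(Q_x^*)^{-1}=\sigma Q_x\sigma$, the same argument applies to $D^*$. So $\|D^{-1}\|\lesssim1/\im k'$.

Divide $\Z$ into cells of length $l\ge\ell_0$. On the cell starting at $x_0$ put
$$
\mathcal T(x)=(e^{ik\sigma}Q_{x-1})\cdots(e^{ik\sigma}Q_{x_0}),\qquad P(x)=e^{-ik(x-x_0)\sigma}\mathcal T(x),
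$$
for $x_0\le x\le x_0+l$. For $Q^V$, $P$ is a martingale. For an ideal sequence, it is a martingale up to a drift $O(g^2l/v^2)$. Stop $P$ when $\|P-1\|$ reaches $1$ and apply Azuma's inequality. For $l\le\mu_1^2g^{-2}$ we get, outside a negligible event,
\begin{equation}\label{azuma}
\max_x\|P(x)-1\|\le\beta:=gv^{-1}\sqrt l\,\log^2g\ll1 .
\end{equation}
This remains true with $\re k'$ in place of $k$ in the definition of $P$. Take that version with $l=\mu_1^2g^{-2}$. The increments of $\mathcal T^{-1}A$ are $\lesssim|DA|+\im k'\,|A|$, so
$$
|A(x)|\lesssim\big(l^{-1/2}+l^{1/2}\im k'\big)\|A\|+l^{1/2}\|DA\|\prec g^{-1}\|DA\| .
$$
The equation for $D^*$ involves the same matrix products. Thus a given row or column of $D^{-1}$ has norm $\prec\eta^{-1/2}$, outside a negligible event. This gives the diagonal bound for $\varrho$. The bound for $\chi\varrho\chi$ follows, since the kernel of $\chi$ is bounded in $\ell^1$ and decays rapidly beyond distance $1/\om_1$.

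\smallskip
\emph{Comparison of two sequences.} Suppose $Q$ and $\wt Q$ both satisfy \eqref{azuma} on a cell, and let $d=\|P(x_0+l)-\wt P(x_0+l)\|$. Let $L(x)$ interpolate linearly from $1$ to $\wt P(x_0+l)^{-1}P(x_0+l)$, and put $\mathcal C=\wt{\mathcal T}L\mathcal T^{-1}$. Then $\mathcal C=1$ at both ends of the cell, $\mathcal C=1+O(\beta)$, and
$$
e^{-ik\sigma}\mathcal C(x+1)e^{ik\sigma}Q_x-\wt Q_x\mathcal C(x)=O(d/l).
$$
On cells where \eqref{azuma} fails, put $\mathcal C=1$; these contribute negligibly below. With $\mathcal C'(x)=e^{-ik'\sigma}\mathcal C(x+1)e^{ik'\sigma}$ we obtain $\wt D\mathcal C=\mathcal C'D+\mathcal R$, where $\mathcal R$ is a multiplication operator of size $O(d/l+\beta|k'-k|)$. Therefore
\begin{equation}\label{comp}
\begin{gathered}
\wt D^{-1}\mathcal C'=(\mathcal C-\wt D^{-1}\mathcal R)D^{-1},\\
\|\wt D^{-1}-D^{-1}\|_2\lesssim\beta\|D^{-1}\|_2+\|\mathcal RD^{-1}\|_2/\im k' .
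\end{gathered}
\end{equation}

\smallskip
\emph{Parts {\rm(i)} and {\rm(ii)}.} Write $\zeta=\eps+\alpha+i\eta=-2\cos k_\zeta$ and $v_\zeta=2\sin k_\zeta$. Substitute
$$
\psi(x)=A_+(x)+A_-(x),\qquad\psi(x-1)=e^{-ik_\zeta}A_+(x)+e^{ik_\zeta}A_-(x).
$$
This gives $(h-\zeta)^{-1}=iv_\zeta^{-1}\iota_+^TD_\zeta^{-1}\iota_-$, where $D_\zeta$ is the operator $D$ for $Q^V$ with $k_\zeta,v_\zeta$ in place of $k',v$. Since $\|D_\zeta-D\|\prec g\om_3$, we have $D_\zeta^{-1}=(1+O(g^{1/2}))D^{-1}$. As $\rho_\eta=(\eta/\pi)|(h-\zeta)^{-1}|^2$, the diagonal bound for $\rho_\eta$ follows.

Let $\mathsf A_\pm$ be the two components of $\mathsf A=D^{-1}\iota_-$. For the first bound in (i) it remains to estimate the cross term $\eta\,\mathsf A_+^*\mathsf A_-$. Translating both factors by one site does not change it. By the equation $D\mathsf A=\iota_-$, the translate of $\mathsf A$ is $e^{ik\sigma}\mathsf A+O(g/v)\mathsf A+O(1)$. Hence
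$$
|1-e^{-2ik}|\,\eta\,\|\mathsf A_+^*\mathsf A_-\|_1\prec\eta\big(g\|\mathsf A\|_2^2+\|\mathsf A\|_2+1\big)\prec g .
$$

Now use \eqref{comp} with $Q=1$, with $\wt Q=Q^V$ or ideal, $l=1/\om_1$, and reference momentum $\re k'$. Then $\beta\prec N^{-1/2}$ and $\mathcal R\prec\om_1N^{-1/2}$. The free operator satisfies $\|D^{-1}(1-\chi)\|\lesssim1/\om_1$ and $\|D^{-1}(1-\chi)\|_2\lesssim\om_1^{-1/2}$. The identity in \eqref{comp} thus gives $\|\wt D^{-1}(1-\chi)\|_2\prec(N\eta)^{-1/2}$, which completes (ii).

With $\eta$ replaced by $y=\eta+\om_1/3$, the inequality in \eqref{comp} gives $\|\wt D^{-1}-D^{-1}\|_2\prec(Ny)^{-1/2}$. The reduction of $\rho$ to $\varrho$ above applies equally at this height, and the second bound in (i) follows.

\smallskip
\emph{Part {\rm(iii)}.} Consider a cell of length $\ell_0$, with $x$ counted from its left end. Put $b=g\sqrt{\ell_0}/v\prec N^{-8}$. Expanding the product and using orthogonality, we find that at the energy $\eps_i$ the final value of $P$ is
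$$
1-ib\,\xi\sigma+b\begin{pmatrix}0&\zeta_i\\\bar\zeta_i&0\end{pmatrix}+O_{L^2}(b^2),\qquad
\xi=\frac{\sum V_x}{\sqrt{\ell_0}},\quad\zeta_i=\frac{-i\sum V_xe^{-2ik_ix}}{\sqrt{\ell_0}} .
$$
The frequencies $2k_i$, $4k_i$ and $2(k_i\pm k_j)$, $i\neq j$, are at distance $\gtrsim\om_{24}$ from $2\pi\Z$. So the covariance of $(\xi,\zeta_1,\zeta_2,\dots)$ is within $O(N^{-8})$ of that of independent standard Gaussians, one real and the others complex.

Yurinskii's coupling \cite[Ch.~10]{Po} applies to this normalised sum of $\ell_0$ bounded independent centred vectors. It gives a Gaussian vector with the same covariance, within $3\ell_0^{-1/10}$ of the sum except with probability $O(\ell_0^{-1/5}\log\ell_0)$. As fourth moments are bounded, the $L^2$ distance is $O(\ell_0^{-1/25})=O(N^{-8})$. We may therefore couple $(\xi,\zeta_i)$, with $L^2$ error $O(N^{-8})$, to independent standard Gaussians $(\wt\xi,\wt\zeta_i)$, each replaced by $0$ if it exceeds $|\log g|$ in modulus. Do this independently in all cells. Put $\wt Q^i=e^{-ib\wt\xi\sigma}Q(b\wt\zeta_i)$ at the left end of each cell, and $\wt Q^i=1$ elsewhere. These sequences also satisfy \eqref{azuma}.

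On one cell, the two matrices $P$ and $\wt P$ differ by $\prec N^{-16}$ in $L^2$. The mean of the first is $1$, and that of the second is $(1-b^2/2)(1+b^2/2)+O(b^4)=1+O(b^4)$. Group $N^8$ such cells into one of length $l=1/\om_8$. In the telescoping sum for the difference of the two products, the centred terms are orthogonal. So
$$
\E d^2\prec N^8N^{-32}+(N^8N^{-32})^2\prec N^{-24}.
$$
Here $\beta\prec N^{-4}$, so $\|\mathcal R\|_2\prec\om_8N^{-12}+N^{-4}\om_3\prec\eta/N$. By \eqref{comp} and the row bound, $\|\wt D^{-1}-D^{-1}\|_2\prec\eta^{-1/2}/N$. Thus $\|\varrho_{Q^V}-\varrho_{\wt Q^i}\|_1\prec1/N$.

It remains to remove the common variable $\wt\xi$. Let $\vartheta_i(0)$ be independent uniform phases. Let $\vartheta_i(x+1)-\vartheta_i(x)$ be $-b\wt\xi$ at the left end of each cell of length $\ell_0$, and $0$ elsewhere. Define
$$
Q^i_x=e^{-i\vartheta_i(x+1)\sigma}\,\wt Q^i_x\,e^{i\vartheta_i(x)\sigma},\qquad\theta_i(x)=\vartheta_i(x+1).
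$$
At the left end of a cell, $Q_x^i=Q(e^{-2i\vartheta_i(x)}b\wt\zeta_i)$. By rotation invariance, conditionally on all the phases, the $Q^i$ are independent ideal sequences. From \eqref{D}, $\varrho_{\wt Q^i}=e^{i\theta_i\sigma}\varrho_{Q^i}e^{-i\theta_i\sigma}$. The uniform initial phases make the construction covariant, and make the $\theta_i(x)$ independent for each $x$. Finally, the Fourier projection onto an arc has kernel $O(1/|x-y|)$, so
$$
\|[e^{i\theta_i},\chi]\|_2^2\lesssim\sum_{x\ge1}x^{-2}\min(1,g^2x/v^2)\prec g^2 .
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{KS}]
Let $(\mathcal Uf)(x)=|x|^{-1}f(1/x)$, a unitary operator in $L^2(\R)$. For a bounded, compactly supported density $r$, put $q(r)=\||\hat r|\,\mathcal U\,|\hat r|\|$, where $|\hat r|$ acts as a Fourier multiplier. This is the norm of the square of the Kunz--Souillard operator. By \cite{KS} (see \cite[Sect.~9.5]{CFKS}), $q(r)<1$. Moreover, if the potential has density $r$ supported in $[-1,1]$, then
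$$
\E\sup_t|e^{-ith}(x,0)|\le C\|r\|_\infty\,q(r)^{|x|/2-1},\qquad|x|\ge2 .
$$
Since $q(p_V)<1$, the projection $P$ onto frequencies in a small interval $[-t_0,t_0]$ satisfies $\|P\mathcal UP\|<1$. Hence $\|(1-P)f\|^2+\|(1-P)\mathcal Uf\|^2\ge c\|f\|^2$. For $r=g^{-1}p_V(\cdot/g)$ we have $|\hat r|\le1-cg^2(1-P)$. It follows that $q(r)\le1-c'g^2$, which proves the lemma.
\end{proof}

\end{document}
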